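\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\def\B#1{\mathbf{#1}}
\def\C#1{\mathcal{#1}}
\def\ol#1{\overline{\mathbf{#1}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}

\title[Linear spaces on cubic hypersurfaces]{Cubic forms representing cubic forms \\ and the growth rate for linear spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any $R$ rational cubic forms in $s\gg Rm^2+R^3(\log 2R)^2$ variables vanish on a rational linear space of dimension $m$. No non-singularity or local solubility is assumed. For $m\ge R\log 2R$ the bound has the correct order of magnitude in both parameters, and it confirms in this range the cubic case of a prediction of Brandes. We deduce it from a representation theorem: under a regularity condition of the same order, a system of $R$ cubic forms represents every system of $R$ cubic forms in $m$ variables over $\mathbb Q$.
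\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Birch \cite{birch57}, rational forms of odd degree have a common rational linear space of any prescribed dimension once they have enough variables. Let $\gamma_d(R,m)$ be the least integer such that any $R$ rational forms of degree $d$ in $s>\gamma_d(R,m)$ variables vanish on an $m$-dimensional subspace of $\mathbb Q^s$. A dimension count shows that $\gamma_d(R,m)\gg_d Rm^{d-1}$, and at the end of \cite{brandes} Brandes suggests that this may be the true order of magnitude. Lampert, Snowden and Ziegler \cite{lsz} have obtained bounds for Birch's theorem that are polynomial in $R$ in every fixed odd degree, with unspecified exponents. To our knowledge, however, the expected order has not been established for any system of two or more forms of odd degree $d\ge3$.

In this paper we establish it for cubic forms, provided that $m$ is slightly larger than $R$. As in \cite{brandes}, we approach linear spaces through the identities
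\begin{equation}\label{rep}
 F^{(\rho)}(t_1\B x_1+\ldots+t_m\B x_m)=\psi^{(\rho)}(t_1,\ldots,t_m)\qquad(1\le\rho\le R),
\end{equation}
in which $F^{(\rho)}\in\mathbb Q[x_1,\ldots,x_s]$ and $\psi^{(\rho)}\in\mathbb Q[t_1,\ldots,t_m]$ are cubic forms. Call the system $\B F$ \emph{$h$-regular} over a field $K$ if it satisfies the following condition: whenever $k$ linearly independent vectors $\B u\in K^R$ give forms $\B u\cdot\B F$ that vanish identically on a subspace of $K^s$, that subspace has codimension at least $hk$. Put
\begin{equation}\label{M}
 M=m+\lceil C_0R\log 2R\rceil,
\end{equation}
where $C_0$ is an absolute constant, so large that always
\begin{equation}\label{M2}
 M\ge m+48R\qquad\text{and}\qquad M\ge 6000R\log_2(2RM).
\end{equation}

\begin{thm}\label{universal}
Suppose that $\B F$ is $240M^2$-regular over $\mathbb Q$. Then for every system $\psi^{(1)},\ldots,\psi^{(R)}$ of rational cubic forms in $m$ variables, the equations \eqref{rep} have a solution in linearly independent vectors $\B x_1,\ldots,\B x_m\in\mathbb Q^s$.
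\end{thm}

A smooth complete intersection is $s/(3R)$-regular (see \cite[Lemma 3.1]{dw26} and the remark before it), so in that case $s\ge720RM^2$ variables suffice. On the other hand, no system in fewer than $Rm^2/6$ variables represents all $\psi$, since there are then more equations than unknowns. For comparison, Theorem 5 of \cite{brandes} treats $\psi=0$ and requires that no form in the rational pencil vanish on a subspace of codimension less than a multiple of $R^5+R^2m^3$. That theorem gives an asymptotic formula, which we do not obtain.

The regularity condition is weak enough to be removed at no cost when $\psi=0$.

\begin{thm}\label{cubic}
One has $\frac16Rm^2\le\gamma_3(R,m)\le240RM^2+m$. In particular,
\[
 \gamma_3(R,m)\ll Rm^2+R^3(\log 2R)^2,
\]
and $\gamma_3(R,m)\asymp Rm^2$ uniformly for $m\ge R\log 2R$.
\end{thm}

Lewis and Schulze-Pillot \cite{lsp} bounded $\gamma_3(R,m)$ by a multiple of $R^{11}m+R^3m^5$, Dietmann \cite{rd08} by one of $R^6m^5+R^4m^6$, and Brandes \cite{brandes} by one of $R^6+R^3m^3$. Quadratic growth in $m$ was proved for a single form by Dietmann and Wooley \cite{dw03}. The same authors have very recently shown that $\gamma_3(R,1)\le30R^2$ \cite{dw26}, which is stronger than Theorem \ref{cubic} when $m=1$. Our result falls short of the full prediction of \cite{brandes} in two respects. It does not give the expected order when $m$ is small compared with $R\log R$, and it does not treat $d\ge5$.

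The difficulty in obtaining linear growth in $R$ is the following. If the vectors $\B x_a$ are chosen one at a time, each must satisfy about $Rm^2$ linear equations. In a regular system an individual form may be annihilated by about $m^2$ linear equations, so one has to show that the equations which actually occur do not annihilate any form. We deduce this from the fact that the expanded equations \eqref{rep} define a complete intersection, which in turn follows from a Hermitian estimate. The cubic equations are then eliminated one at a time, so that the only arithmetic input concerns systems of quadratic forms and single diagonal cubic forms.

Several ideas are taken from earlier work. The reduction to regular systems is a variant of the use of semistability in \cite{dw26}, and minimal models go back to Schmidt \cite{schmidt}. Lemma \ref{descent} follows Kempf \cite{kempf}. Lemma \ref{balanced} and the norm inequality in Lemma \ref{dimension} are versions of the Kempf--Ness argument \cite{kn} as used by Derksen \cite{derksen}. The use of multiplicities in Lemma \ref{count} is modelled on zero estimates such as Philippon's \cite{phil}. The elimination in Section \ref{elimination} is that of Leep and Schmidt \cite{ls}, with real approximation added.

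\section{Notation and Setting}

Let $\Phi^{(\rho)}$ be the symmetric trilinear form with $\Phi^{(\rho)}(\B x,\B x,\B x)=F^{(\rho)}(\B x)$, and write $\Phi_{\B u}=\sum_\rho u_\rho\Phi^{(\rho)}$. Comparing coefficients turns \eqref{rep} into a system
\begin{equation}\label{expanded}
 \Phi^{(\rho)}(\B x_a,\B x_b,\B x_c)=n^{(\rho)}_{abc}\qquad(1\le\rho\le R,\ 1\le a\le b\le c\le m)
\end{equation}
of $N_m=R\binom{m+2}3$ equations. We write $\ol x=(\B x_1,\ldots,\B x_k)$ for a tuple of vectors, and $\C F_k$ for the affine variety of complex $k$-tuples on whose span all the $F^{(\rho)}$ vanish. For any $k$-tuple put
\[
 L(\ol x)=\{\B y:\Phi^{(\rho)}(\B x_a,\B x_b,\B y)=0\text{ for all }\rho\text{ and all }a\le b\le k\}.
\]

The definition of regularity makes sense for symmetric $d$-linear forms over any field, where such a form is said to vanish on a subspace $A$ if it vanishes on $A^d$. We need it for $d=2$ and $d=3$. Taking $A=0$ shows that an $h$-regular system has $s\ge hR$. The norm $\|\cdot\|$ of a complex tensor is the Euclidean norm of its array of entries, and $e_p(x)=\exp(2\pi ix/p)$.

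\section{Regular systems}

In this section $\Phi^{(1)},\ldots,\Phi^{(R)}$ are symmetric $d$-linear forms on $K^s$. A \emph{weighting} consists of bases $(\B u_\rho)$ of $K^R$ and $(\B v_i)$ of $K^s$, together with real numbers $\omega_\rho$ and $\eta_i\ge0$. It is \emph{admissible} if
\[
 \omega_\rho\le\eta_{i_1}+\ldots+\eta_{i_d}\qquad\text{whenever }\ \Phi_{\B u_\rho}(\B v_{i_1},\ldots,\B v_{i_d})\ne0.
\]

\begin{lem}\label{weights}
If the system is $h$-regular over $K$, then every admissible weighting satisfies $h\sum_\rho\max(\omega_\rho,0)\le d\sum_i\eta_i$.
\end{lem}

\begin{proof}
For $\theta>0$, the forms $\Phi_{\B u_\rho}$ with $\omega_\rho>\theta$ vanish on the span of those $\B v_i$ for which $d\eta_i\le\theta$. Hence $h\,\#\{\rho:\omega_\rho>\theta\}\le\#\{i:d\eta_i>\theta\}$. Integrate over $\theta$.
\end{proof}

\begin{lem}\label{descent}
A system that is $dh$-regular over a perfect field $K$ is $h$-regular over every algebraically closed field containing $K$.
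\end{lem}

\begin{proof}
By the Nullstellensatz it suffices to treat $\overline K$. Among the admissible weightings over $\overline K$, maximise
\[
 \Theta=h\sum\omega_\rho-\sum\eta_i-\sum\omega_\rho^2-\sum\eta_i^2.
\]
The maximum is attained, since there are only finitely many patterns of non-zero entries. Suppose that the forms indexed by a subspace $U$ vanish on $A$, and that $\codim A<h\dim U$. Choose bases extending bases of $U$ and $A$. Give weight $\epsilon$ to the $\B u_\rho$ in $U$ and to the $\B v_i$ outside $A$, and weight $0$ to the others. For small $\epsilon>0$ this shows that the maximum is positive.

Both $\Theta$ and admissibility depend only on the two filtrations
\[
 \langle\B u_\rho:\omega_\rho\ge\theta\rangle\quad\text{and}\quad\langle\B v_i:\eta_i\le\theta\rangle\qquad(\theta\in\mathbb R).
\]
Any two filtrations of a vector space have a common adapted basis, so two maximisers may be written in the same bases. Their average is admissible, and by strict concavity they coincide. The maximising filtrations are therefore Galois invariant, and so are defined over $K$. Lemma \ref{weights} now gives $h\sum\omega_\rho\le\sum\eta_i$, whence $\Theta\le0$. This is a contradiction.
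\end{proof}

\begin{lem}\label{bounded}
Let $K$ be $\mathbb C$ or $\mathbb Q_p$, let the system be $h$-regular over $K$, and fix $b>1$ and $C>0$. Consider the weightings whose bases lie in fixed compact subsets of $\mathrm{GL}_R(K)$ and $\mathrm{GL}_s(K)$, and which satisfy
\[
 |\Phi_{\B u_\rho}(\B v_{i_1},\ldots,\B v_{i_d})|\le Cb^{\eta_{i_1}+\ldots+\eta_{i_d}-\omega_\rho},
 \qquad h\sum\omega_\rho-(d+1)\sum\eta_i\ge-C.
\]
Their weights are bounded.
\end{lem}

\begin{proof}
Otherwise take a sequence with unbounded weights, divide the weights by their largest modulus, and pass to a convergent subsequence. The limit is an admissible weighting whose weights are not all zero, and it satisfies $h\sum\omega_\rho\ge(d+1)\sum\eta_i$. Lemma \ref{weights} forces all $\eta_i$ to vanish and all $\omega_\rho$ to be non-positive. Since $\sum\omega_\rho\ge0$, the $\omega_\rho$ vanish too, which is a contradiction.
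\end{proof}

\begin{lem}\label{balanced}
Let $d=3$, and let the system be $h$-regular over $\mathbb C$. After invertible complex linear changes of the variables and of the forms, the tensors $\Phi^{(\rho)}$ are orthonormal, and
\begin{equation}\label{spread}
 \sum_\rho\|\Phi^{(\rho)}(\B v,\cdot,\cdot)\|^2\le\frac4{3h}\|\B v\|^2\qquad(\B v\in\mathbb C^s).
\end{equation}
\end{lem}

\begin{proof}
Consider a Hermitian norm on $\mathbb C^R$, and a Hermitian norm on $\mathbb C^s$ that dominates the standard one. These have orthonormal bases of the shape $\exp(\omega_\rho/2)\B u_\rho$ and $\exp(-\eta_i/2)\B v_i$, where $(\B u_\rho)$ and $(\B v_i)$ are unitary and $\eta_i\ge0$. Let $S$ be the sum of the squared moduli of all entries of the system in these bases. Subject to $S\le R$, maximise $h\sum\omega_\rho-4\sum\eta_i$. The maximum exists by Lemma \ref{bounded}, and we use the corresponding bases as coordinates.

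Clearly $S=R$. The Gram matrix of the tensors $\Phi^{(\rho)}$ is non-singular by regularity, and has trace $R$. If it were not the identity, its determinant would be less than $1$. Orthonormalising the forms would then increase $\sum\omega_\rho$ without changing $S$. Hence the forms are orthonormal.

Now let $\B v$ be a unit vector, and let $\mu$ be the left hand side of \eqref{spread}. Multiply the squared norm in the direction of $\B v$ by $1+\epsilon$. To first order in $\epsilon>0$, this increases $\sum\eta_i$ by $\epsilon$ and decreases $S$ by $3\epsilon\mu$. We may therefore increase every $\omega_\rho$ by $3\epsilon\mu/R$, and maximality gives $3h\mu\le4$.
\end{proof}

We also record a standard tangent space argument.

\begin{lem}\label{tangent}
Over an algebraically closed field, let $B_{\B y}$ be a symmetric bilinear form depending linearly on $\B y$, and let $B$ be a fixed symmetric bilinear form. Suppose that $B+B_{\B y}$ has rank at most $t$ for all $\B y$ in a variety $Y$. Then there are a linear space $Y'$ with $\dim Y'=\dim Y$ and a subspace $A$ of codimension at most $t$ such that $B_{\B w}$ vanishes on $A$ for all $\B w\in Y'$.
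\end{lem}

\begin{proof}
We may assume that $Y$ is irreducible and that $t$ is the largest rank on $Y$. Take a smooth point of rank $t$. Let $Y'$ be the tangent space there, and let $A$ be the radical of the form at this point. In a suitable basis the form has an invertible leading $t\times t$ block and no other non-zero entries. The minors of order $t+1$ bordering this block vanish on $Y$, and their derivatives along $\B w\in Y'$ are non-zero multiples of the entries of $B_{\B w}$ on $A$.
\end{proof}

\section{The variety of linear spaces}

In this section $\B F$ is a rational cubic system that is $h$-regular over $\mathbb C$. Let $\alpha=(\alpha_{\rho abc})$ be an array, symmetric in $a,b,c\in\{1,\ldots,k\}$, and put
\[
 G_\alpha(\ol x)=\sum_\rho\sum_{a,b,c}\alpha_{\rho abc}\Phi^{(\rho)}(\B x_a,\B x_b,\B x_c).
\]
This is a cubic form in $sk$ variables. Write $\Psi_\alpha$ for its trilinear form, and $c(\alpha)$ for the codimension of the locus $\nabla G_\alpha=0$. By \cite[Lemma 2.2]{dw26}, a complex cubic form whose gradient vanishes in codimension $c$ vanishes on a linear subspace of codimension at most $c$.

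\begin{lem}\label{dimension}
The closed cone $\{\alpha:c(\alpha)\le\tau\}$ has dimension at most $4\tau(k^2+Rk)/h$.
\end{lem}

\begin{proof}
Use the coordinates of Lemma \ref{balanced}, and let $Y$ be an irreducible component of the cone. Regard $\alpha$ as a matrix with rows indexed by $(\rho,a)$ and columns indexed by $(b,c)$. Among the points of $Y$ with operator norm at most $1$, choose $\alpha$ with $\|\alpha\|$ maximal. Let $t$ be the number of its singular values that are equal to $1$.

Require a matrix to act as $\alpha$ does on the corresponding left and right singular vectors. This amounts to at most $t(k^2+Rk)$ complex affine-linear conditions. Every nearby matrix satisfying them has operator norm at most $1$, because the remaining singular values of $\alpha$ are smaller than $1$. If $\dim Y>t(k^2+Rk)$, these conditions cut out a subvariety of $Y$ of positive dimension at $\alpha$, on which $\|\cdot\|^2$ has a local maximum. This contradicts the maximum principle. Hence
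\[
 \dim Y\le t(k^2+Rk)\le\|\alpha\|^2(k^2+Rk).
\]

Since the $\Phi^{(\rho)}$ are orthonormal, we have $\|\Psi_\alpha\|=\|\alpha\|$. Since $\alpha$ has operator norm at most $1$, it follows from \eqref{spread} that
\[
 \|\Psi_\alpha(\ol x,\cdot,\cdot)\|^2\le\sum_{\rho,a}\|\Phi^{(\rho)}(\B x_a,\cdot,\cdot)\|^2\le\frac4{3h}\|\ol x\|^2.
\]
The form $\Psi_\alpha$ vanishes on a subspace of codimension at most $\tau$. In an orthonormal basis adapted to that subspace, each non-zero entry involves one of at most $\tau$ basis vectors in one of its three arguments. Thus $\|\alpha\|^2\le3\tau\cdot4/(3h)$, and the lemma follows.
\end{proof}

\begin{lem}\label{ci}
If $h\ge16(k^2+Rk)$, then every component of $\C F_k$ has codimension $N_k$. Consequently, any $l$ linearly independent complex combinations of its $N_k$ defining forms define a variety of pure codimension $l$.
\end{lem}

\begin{proof}
Let $p$ be a large prime. In this proof implied constants may depend on everything except $p$ and $\alpha$. Two Weyl differencing steps give
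\[
 \Big|p^{-sk}\sum_{\ol x\bmod p}e_p(G_\alpha(\ol x))\Big|^4\le p^{-2sk}\,\#\{(\ol x,\ol y):\Psi_\alpha(\ol x,\ol y,\cdot)=0\}.
\]
The cone on the right meets the diagonal in the locus $\nabla G_\alpha=0$. Its codimension is therefore at least $c(\alpha)$, computed over $\overline{\mathbb F}_p$, and the right hand side is $O(p^{-c(\alpha)})$.

For large $p$ the loci in Lemma \ref{dimension} retain their dimensions modulo $p$. Hence there are $O(p^{\tau/4})$ arrays $\alpha$ over $\mathbb F_p$ with $c(\alpha)=\tau$. By orthogonality,
\[
 \#\C F_k(\mathbb F_p)\ll p^{sk-N_k}\sum_\alpha p^{-c(\alpha)/4}\ll p^{sk-N_k}.
\]
Apply the Lang--Weil estimate \cite{lw} at primes that split completely in a field of definition of the components. It shows that no component has dimension greater than $sk-N_k$. The reverse inequality and the last assertion hold because each further form lowers the dimension of an irreducible cone by at most one.
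\end{proof}

We can now find a real linear space at which neither the linear nor the quadratic equations for a further vector degenerate.

\begin{lem}\label{real}
Suppose that $M\ge48R$ and $h\ge80M^2$. There is a real point $\ol x$ of $\C F_M$ with the following properties.
\begin{enumerate}
\item[(A)] The linear forms $\Phi^{(\rho)}(\B x_a,\B x_b,\cdot)$ with $1\le\rho\le R$ and $a\le b\le M$ are linearly independent.
\item[(B)] If $\B u_1,\ldots,\B u_M\in\mathbb C^R$ are not all zero, then $\sum_a\Phi_{\B u_a}(\B x_a,\cdot,\cdot)$ has rank greater than $M^2/12$ on $L(\ol x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{ci} applies for all $k\le2M$. We first show that (A) and (B) hold at a general point of each component $Z$ of $\C F_M$.

If (A) failed throughout $Z$, the variety $\{(\ol x,\B y):\ol x\in\C F_M,\ \B y\in L(\ol x)\}$ would have codimension smaller than its number of equations. This contradicts Lemma \ref{ci}.

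Next we claim that, for general $\ol x\in Z$,
\begin{equation}\label{survive}
 \text{no $\Phi_{\B u}$ with $\B u\ne\B 0$ vanishes on a subspace of codimension $\le M^2/6$ in $L(\ol x)$.}
\end{equation}
Suppose otherwise. The vector $\B u$ varies in a projective space of dimension $R-1$, so one fixed $\B u$ serves for a set of $\ol x$ of codimension at most $R-1$ in $Z$. Consider the system
\[
 \ol x\in\C F_M,\qquad\B y_1,\ldots,\B y_M\in L(\ol x),\qquad\Phi_{\B u}(\B y_a,\B y_b,\B y_c)=0\quad(a\le b\le c).
\]
By Lemma \ref{ci}, the last group of equations raises the codimension by $\binom{M+2}3$. On the other hand, they are satisfied when all $\B y_a$ lie in the subspace in question. Hence $\binom{M+2}3\le R-1+M^3/6$. This is false, and \eqref{survive} follows.

Now suppose that (B) fails on a dense subset of $Z$. After renumbering the vectors, there is a non-empty open subset $Z^\circ$ of $\C F_M$ on which \eqref{survive} holds and (B) fails with $\B u_M\ne\B 0$. Fix a point $\ol x\in Z^\circ$, and put $L'=L(\B x_1,\ldots,\B x_{M-1})$. The vectors $\B x$ with $(\B x_1,\ldots,\B x_{M-1},\B x)\in Z^\circ$ form a non-empty open subset of a variety cut out in $L'$ by $RM$ equations. Hence one fixed choice of $\B u_1,\ldots,\B u_M$, with $\B u_M\ne\B 0$, serves for a set $Y$ of vectors $\B x$ of codimension at most $2RM$ in $L'$.

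Each space $L(\B x_1,\ldots,\B x_{M-1},\B x)$ has codimension at most $RM$ in $L'$. So for $\B x\in Y$ the form
\[
 \sum_{a<M}\Phi_{\B u_a}(\B x_a,\cdot,\cdot)+\Phi_{\B u_M}(\B x,\cdot,\cdot)
\]
has rank at most $M^2/12+2RM$ on $L'$. Take $Y'$ and $A$ from Lemma \ref{tangent}. Then $\Phi_{\B u_M}$ vanishes on $Y'\cap A$, which has codimension at most $M^2/12+4RM\le M^2/6$ in $L'$. Intersecting with $L(\ol x)$ contradicts \eqref{survive}.

It remains to find a real point. Regard $\C F_M$ as a subvariety of $(\mathbb P^{s-1})^M$. Its points violating (A) or (B) lie in a closed set $\C E$ of codimension greater than $N_M$. The polynomial
\[
 \prod_{a\le b\le c}(w_a+w_b+w_c)^R
\]
is non-zero modulo $2$, since each of its factors is. Let $\prod_aw_a^{d_a}$ be a monomial with odd coefficient. Then $\sum d_a=N_M$ and $d_a\le R\binom{M+1}2<s$. A general product of real linear subspaces $\mathbb P^{d_1}\times\ldots\times\mathbb P^{d_M}$ avoids $\C E$ and meets $\C F_M$ in finitely many points. By the multihomogeneous B\'ezout theorem their number, counted with multiplicity, is odd. Complex conjugation preserves multiplicities, so one of them is real.
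\end{proof}

\section{Systems of quadratic forms}

We shall have to solve about $RM$ quadratic equations whose rank is only of order $M^2$. The bounds of Leep \cite{leep} and Martin \cite{martin} for $p$-adic solubility are quadratic in the number of equations and do not suffice for this, so we prove a bound that does.

\begin{lem}\label{count}
Let $B^{(1)},\ldots,B^{(N)}$ be symmetric bilinear forms over $\mathbb F_p$ that are $\lambda$-regular over $\overline{\mathbb F}_p$, where $\lambda$ is a positive integer. Write $r(\B u)$ for the rank of $\B u\cdot\B B$. Then
\[
 \#\{\B u\in\mathbb F_p^N:r(\B u)\le t\}\le(3pN)^{2t/\lambda}.
\]
\end{lem}

\begin{proof}
Denote the set in question by $\C U$. Let $c_j$ be the least number such that
\[
 \sum_{\B u\in\C U}\mult_{\B u}Y\le c_j\deg Y
\]
for all irreducible $Y\subset\mathbb A^N$ of dimension $j$ over $\overline{\mathbb F}_p$. Thus $c_0\le1$ and $\#\C U\le c_N$. Suppose that a polynomial of degree $D$ does not vanish on $Y$, and vanishes to order at least $\mu$ at every point of $\C U$. The cycle that it cuts on $Y$ has degree at most $D\deg Y$, and has multiplicity at least $\mu\mult_{\B u}Y$ at each $\B u\in\C U$ (see \cite[Chapter 12]{fulton}). So if every $Y$ of dimension $j$ admits such a polynomial, then $c_j\le(D/\mu)c_{j-1}$.

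For any $j\ge1$ we may use $u_i^p-u_i$, where $u_i$ is a coordinate that is not constant on $Y$. This gives $c_j\le pc_{j-1}$.

Now let $j>2t/\lambda$. By Lemma \ref{tangent} and regularity, the rank is at least $\lambda j$ somewhere on $Y$. Hence some minor of order $\lambda j$ does not vanish on $Y$. It has degree $\lambda j$ and vanishes to order at least $\lambda j-t$ on $\C U$. Therefore
\[
 c_j\le\Big(1-\frac t{\lambda j}\Big)^{-1}c_{j-1}\le\exp\Big(\frac{2t}{\lambda j}\Big)c_{j-1}.
\]
Multiply these inequalities, using $\sum_{j\le N}1/j\le\log3N$.
\end{proof}

\begin{lem}\label{padic}
Any $N$ quadratic forms over $\mathbb Q_p$ in more than $400N\log_22N$ variables have a common non-trivial zero.
\end{lem}

\begin{proof}
Put $\lambda=\lceil16\log_216N\rceil$ and $h=6\lambda+3$, so that $\lambda\ge64$ and $h\le400\log_22N$. We show by induction on $N'\le N$ that $N'$ forms in more than $hN'$ variables have a non-trivial zero. If the system is not $h$-regular over $\mathbb Q_p$, we restrict to a subspace on which some combinations vanish and apply the induction hypothesis. So we may suppose that it is $h$-regular, with $N'\ge1$ forms $\B Q$ in $n$ variables.

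Consider lattices $\Lambda\subset\mathbb Z_p^n$ and $\Omega\subset\mathbb Q_p^{N'}$ such that $\B u\cdot\B Q$ has integral coefficients on $\Lambda$ for every $\B u\in\Omega$. They have bases $p^{\eta_i}\B v_i$ and $p^{-\omega_\rho}\B u_\rho$, where $(\B v_i)$ and $(\B u_\rho)$ are unimodular and $\eta_i\ge0$. By Lemma \ref{bounded}, applied to the polar forms, we may choose the lattices so as to maximise $h\sum\omega_\rho-3\sum\eta_i$. Take coordinates in these lattices and reduce modulo $p$.

Suppose that $k$ independent combinations of the reduced forms vanish identically on a subspace of codimension $c$. Replace $\Lambda$ by the inverse image of that subspace and divide lifts of these combinations by $p$. This raises $\sum\eta_i$ by $c$ and $\sum\omega_\rho$ by $k$, so $c\ge hk/3$ by maximality. A quadratic form whose polar form is zero is itself zero if $p$ is odd, and is the square of a linear form if $p=2$. The reduced polar forms are therefore $(h/3-1)$-regular over $\mathbb F_p$. By Lemma \ref{descent} they are $\lambda$-regular over $\overline{\mathbb F}_p$.

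In particular $r(\B u)\ge\lambda$ for $\B u\ne\B 0$. The bound in Lemma \ref{count} is at most $p^{t/8}$, so
\[
 \sigma=\sum_{\B u\ne\B 0}p^{-r(\B u)/4}\le\sum_{t\ge64}p^{-t/8}<\tfrac13.
\]
A normalised quadratic exponential sum whose polar form has rank $r$ has modulus at most $p^{-r/2}$. Hence the reduced system has at least $(1-\sigma)p^{n-N'}$ zeros.

A singular zero lies in the radical of the polar form of $\B u\cdot\B Q$ for some $\B u\ne\B 0$. On this radical the polar form of $\B v\cdot\B Q$ has rank at least $r(\B v)-2r(\B u)$, so its normalised exponential sum there has modulus at most $p^{-(r(\B v)-2r(\B u))/4}$. The number of singular zeros is therefore at most
\[
 \sum_{\B u\ne\B 0}p^{n-r(\B u)-N'}\sum_{\B v}p^{r(\B u)/2-r(\B v)/4}\le\sigma(1+\sigma)p^{n-N'}.
\]
Since $\sigma(1+\sigma)<1-\sigma$, there is a non-singular zero. It lifts by Hensel's lemma.
\end{proof}

We use the following theorem of Rydin Myerson \cite[Theorem 1.2]{myerson}. Suppose that $N$ integral quadratic forms in $n$ variables define a variety of codimension $N$, and that every non-trivial real combination of them has rank greater than $8N$. Let $\C B\subset[-1,1]^n$ be a box with sides of length at most $1$. Then the number of integral zeros in $P\C B$ is $(\mathfrak I\mathfrak S+o(1))P^{n-2N}$. Here $\mathfrak I\mathfrak S>0$ if there are non-singular zeros in the interior of $\C B$ and over every $\mathbb Q_p$.

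\begin{lem}\label{quadrics}
Consider $N$ rational polynomials of degree two. Suppose that every non-trivial complex combination of their quadratic parts has rank greater than $500N\log_22N$. Then every non-singular real zero is a limit of rational zeros.
\end{lem}

\begin{proof}
Homogenising does not lower the ranks. The Jacobian matrix of the homogenised system drops rank only on the union of the radicals of the forms in its pencil. This is a cone of codimension greater than $499N\log_22N$. In particular the system defines a variety of codimension $N$.

A general rational subspace of dimension $\lfloor400N\log_22N\rfloor+1$ meets this cone only at the origin. Applying Lemma \ref{padic} to that subspace gives a non-singular zero over every $\mathbb Q_p$. Now apply Rydin Myerson's theorem to small boxes about a multiple of the given real zero, and dehomogenise.
\end{proof}

\section{Proof of Theorem \ref{universal}}\label{elimination}

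By Lemma \ref{descent} the system $\B F$ is $80M^2$-regular over $\mathbb C$. Let $(\B z_1,\ldots,\B z_M)$ be the real point given by Lemma \ref{real}.

Let $\ol x$ be a $k$-tuple, let $\B n$ be a vector of right hand sides, and let $0\le j\le R$. Denote by $\C S_j(\ol x;\B n)$ the following system in the unknown $\B y$:
\begin{align*}
 \Phi^{(\rho)}(\B x_a,\B x_b,\B y)&=n^{(\rho)}_{ab}&&(1\le\rho\le R,\ a\le b\le k),\\
 \Phi^{(\rho)}(\B x_a,\B y,\B y)&=n^{(\rho)}_a&&(1\le\rho\le R,\ a\le k),\\
 F^{(\rho)}(\B y)&=n^{(\rho)}&&(1\le\rho\le j).
\end{align*}
Suppose that $k<M$ and that $(\ol x,\B y)$ is close to $(\B z_1,\ldots,\B z_{k+1})$. We make two observations.

First, by (A), the left hand sides of $\C S_R$ have linearly independent gradients with respect to $\B y$. By the implicit function theorem, a real solution therefore persists under small changes of $\ol x$ and $\B n$. Note that $\B z_{k+1}$ solves $\C S_R(\B z_1,\ldots,\B z_k;\B 0)$.

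Secondly, every non-trivial combination $\sum_{a\le k}\Phi_{\B u_a}(\B x_a,\cdot,\cdot)$ has rank greater than $M^2/12$ on $L(\ol x)$. At $(\B z_1,\ldots,\B z_k)$ this follows from (B), since $L(\B z_1,\ldots,\B z_k)$ contains $L(\B z_1,\ldots,\B z_M)$. It remains true nearby, because $L(\ol x)$ varies continuously by (A) and the coefficients may be confined to the unit sphere.

\begin{lem}\label{induction}
Let $0\le j\le R$ and $k\ge0$ satisfy $k+1+16j\le M$. There is a neighbourhood $\C N_{j,k}$ of $(\B z_1,\ldots,\B z_{k+1})$ with the following property. If $\ol x$ and $\B n$ are rational, and $\B w$ is a real solution of $\C S_j(\ol x;\B n)$ with $(\ol x,\B w)\in\C N_{j,k}$, then $\B w$ is a limit of rational solutions.
\end{lem}

\begin{proof}
We use induction on $j$. Let $j=0$. If $k=0$ there are no equations. Otherwise the linear equations define a rational affine space parallel to $L(\ol x)$, and $Rk$ quadratic equations remain on it. By \eqref{M2} we have $M^2/12\ge500RM\log_2(2RM)$, so the two observations allow us to apply Lemma \ref{quadrics}.

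Now let $j\ge1$, and put $\B w_1=\B w$. If $\C N_{j,k}$ is small enough, the first observation provides real vectors $\B w_2,\ldots,\B w_{17}$ such that
\[
 \B w_i\text{ solves }\C S_{j-1}(\ol x,\B w_1,\ldots,\B w_{i-1};\B 0),\qquad F^{(j)}(\B w_i)\ne0\qquad(2\le i\le17),
\]
and such that $(\ol x,\B w_1,\ldots,\B w_i)\in\C N_{j-1,k+i-1}$ for $1\le i\le17$. These neighbourhoods exist because $k+17+16(j-1)\le M$.

Apply the induction hypothesis and the implicit function theorem alternately. We obtain rational vectors $\B y_1,\ldots,\B y_{17}$, arbitrarily close to $\B w_1,\ldots,\B w_{17}$, such that $\B y_1$ solves $\C S_{j-1}(\ol x;\B n)$ and $\B y_i$ solves $\C S_{j-1}(\ol x,\B y_1,\ldots,\B y_{i-1};\B 0)$ for $i\ge2$.

Put $\B y=\B y_1+\sum_{i\ge2}t_i\B y_i$. In the expansions of $\Phi^{(\rho)}(\B x_a,\B y,\B y)$ and $F^{(\rho)}(\B y)$, every term that involves two different $\B y_i$ vanishes. It follows that $\B y$ solves $\C S_{j-1}(\ol x;\B n)$ for all values of the $t_i$, and that the one remaining equation is
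\begin{equation}\label{diagonal}
 \big(F^{(j)}(\B y_1)-n^{(j)}\big)+\sum_{i=2}^{17}F^{(j)}(\B y_i)t_i^3=0.
\end{equation}
As the $\B y_i$ approach the $\B w_i$, the constant term tends to zero and the other coefficients stay away from zero. Thus \eqref{diagonal} has real solutions tending to the origin.

If the constant term vanishes, take all $t_i=0$. Otherwise \eqref{diagonal} homogenises to a non-singular cubic form in $17$ variables. Such a form has a non-trivial zero over every $\mathbb Q_p$ by \cite{lewis}. By Birch's theorem \cite{birch62} its rational zeros are therefore dense among its real zeros. In either case we obtain rational solutions $\B y$ of $\C S_j(\ol x;\B n)$ arbitrarily close to $\B w$.
\end{proof}

To prove the theorem, let $\epsilon$ be a small non-zero rational number, and multiply the right hand sides of \eqref{expanded} by $\epsilon^3$. The equations whose largest index is $k+1$ form a system $\C S_R(\B x_1,\ldots,\B x_k;\B n)$ for $\B x_{k+1}$, with $\B n$ small. Suppose that rational $\B x_1,\ldots,\B x_k$ close to $\B z_1,\ldots,\B z_k$ have been found, where $k<m$. By the first observation this system has a real solution close to $\B z_{k+1}$. Since $m+16R\le M$, Lemma \ref{induction} replaces it by a rational one.

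After $m$ steps we have a rational representation of $\epsilon^3\psi$ as close to $(\B z_1,\ldots,\B z_m)$ as we please. Property (A) implies that the $\B z_a$ are linearly independent, and hence so are the $\B x_a$. The vectors $\B x_a/\epsilon$ satisfy \eqref{rep}. This proves Theorem \ref{universal}.

\section{Linear spaces on the intersection of cubic hypersurfaces}

We now prove Theorem \ref{cubic}. Put $H=240M^2$. We show by induction on $R'\le R$ that any $R'$ rational cubic forms in $s\ge HR'+m$ variables vanish on a rational $m$-space. This is trivial for $R'=0$.

If the system is $H$-regular over $\mathbb Q$, apply Theorem \ref{universal} with $\psi=0$. This is permitted because the quantity \eqref{M} increases with $R$. Otherwise $k\ge1$ independent rational combinations vanish on a rational subspace of codimension less than $Hk$. That subspace has dimension greater than $H(R'-k)+m$, and at most $R'-k$ forms remain to be solved on it. The induction hypothesis applies, and the upper bound follows.

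For the lower bound, note that the Grassmannian of $m$-spaces has dimension $m(s-m)$, and that containing a given $m$-space imposes $N_m$ independent linear conditions on $\B F$. So if $m\le s<m+R(m+1)(m+2)/6$, the systems that vanish on some complex $m$-space lie in a proper closed subset of the space of all systems. Some rational system lies outside this subset, whence $\gamma_3(R,m)\ge Rm^2/6$. This completes the proof.

The upper bound also holds over $\mathbb Q_p$, since rational systems are dense and the $p$-adic Grassmannian is compact. Over a number field of degree $D$ it holds with $DR$ in place of $R$, as one sees by expanding the forms in a basis.

It remains to ask what is needed for the rest of the prediction in \cite{brandes}. For fixed $R$ and $m\to\infty$, Theorem \ref{cubic} places $\gamma_3(R,m)/(Rm^2)$ between $1/6$ and $240+o(1)$, and we have not tried to optimise the constant. The restriction on $m$ is more serious. Consider forms $F^{(\rho)}=\sum_{j\le t}Q_jL_j^{(\rho)}$, with quadratic forms $Q_j$ and linear forms $L_j^{(\rho)}$. The equations of $\C F_m$ then lie in an ideal generated by $t\binom{m+1}2$ quadratic forms, so they do not define a complete intersection when $t<R(m+2)/3$. One does not expect such a system to be simplified by fewer than about $t$ linear equations per form. This suggests that a method based on linear sections alone cannot do better than $R^2m$ variables, and that for $m$ much smaller than $R$ the quadratic factors must be treated directly. Factors of even degree are also the first obstacle in degree five and above, where we have no result.

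\begin{thebibliography}{99}

\bibitem{birch57} B. J. Birch, \emph{Homogeneous forms of odd degree in a large number of variables}, Mathematika 4 (1957), 102--105.

\bibitem{birch62} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A 265 (1962), 245--263.

\bibitem{brandes} J. Brandes, \emph{Forms representing forms and linear spaces on hypersurfaces}, Proc. London Math. Soc. 108 (2014), 809--835.

\bibitem{derksen} H. Derksen, \emph{The $G$-stable rank for tensors and the cap set problem}, Algebra Number Theory 16 (2022), 1071--1097.

\bibitem{rd08} R. Dietmann, \emph{Systems of cubic forms}, J. London Math. Soc. 77 (2008), 666--686.

\bibitem{dw03} R. Dietmann and T. D. Wooley, \emph{Pairs of cubic forms in many variables}, Acta Arith. 110 (2003), 125--140.

\bibitem{dw26} R. Dietmann and T. D. Wooley, \emph{Systems of cubic forms: semistability, minimal models and local solubility}, arXiv:2612.43720.

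\bibitem{fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.

\bibitem{kn} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{lsz} A. Lampert, A. Snowden and T. Ziegler, \emph{Polynomial bounds for Birch's theorem}, arXiv:2512.00697.

\bibitem{lw} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954), 819--827.

\bibitem{leep} D. B. Leep, \emph{Systems of quadratic forms}, J. Reine Angew. Math. 350 (1984), 109--116.

\bibitem{ls} D. B. Leep and W. M. Schmidt, \emph{Systems of homogeneous equations}, Invent. Math. 71 (1983), 539--549.

\bibitem{lewis} D. J. Lewis, \emph{Cubic homogeneous polynomials over $p$-adic number fields}, Ann. of Math. 56 (1952), 473--478.

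\bibitem{lsp} D. J. Lewis and R. Schulze-Pillot, \emph{Linear spaces on the intersection of cubic hypersurfaces}, Monatsh. Math. 97 (1984), 277--285.

\bibitem{martin} G. Martin, \emph{Solubility of systems of quadratic forms}, Bull. London Math. Soc. 29 (1997), 385--388.

\bibitem{phil} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383.

\bibitem{myerson} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018), 205--235.

\bibitem{schmidt} W. M. Schmidt, \emph{Simultaneous $p$-adic zeros of quadratic forms}, Monatsh. Math. 90 (1980), 45--65.

\end{thebibliography}

\end{document}
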